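\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ot}{\tilde O}
\newcommand{\DDG}{\mathit{DDG}}

\title{Dynamic Exact Distances in Planar Graphs in $\Ot(n^{5/8})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dynamic distance oracle reports distances in a graph whose arcs fail, recover and change their weights. For exact distances in weighted planar graphs, the $\Ot(n^{2/3})$ time per operation obtained by Fakcharoenphol and Rao in 2001 has been improved in the literature only by logarithmic factors, unless the updates are known in advance or weights only decrease. We give an online oracle for directed planar graphs with nonnegative real weights that has $\Ot(n^{5/8})$ query time and $\Ot(n^{5/8})$ amortized update time. Its answers are always correct, and the update bound holds with high probability. The main step is to maintain the dense distance graph of an $r$-vertex region in $\Ot(r^{5/6})$ amortized time per update, although one update may change all of its $\Theta(r)$ entries.
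\end{abstract}

\section{Introduction}

Links in a road or communication network go down, come back, and become faster or slower. A fault-tolerant oracle or labeling scheme prepares for a few such events. A \emph{dynamic distance oracle} has to follow an unbounded sequence of them, and to report the current distance between any two vertices at any moment.

In planar graphs, the standard approach divides the graph into regions of size $r$ and represents each region by the distances among its $O(\sqrt r)$ boundary vertices. Passing over the boundaries of all regions costs about $n/\sqrt r$. Dealing with a damaged region costs about $r$. The two costs meet at $n^{2/3}$. This balance gives the time per operation of the dynamic oracle of Fakcharoenphol and Rao~\cite{FR}, and also the size of the single-fault distance labels of Bar-Natan, Charalampopoulos, Gawrychowski, Mozes and Weimann~\cite{BCGMW}. In this work we study the dynamic problem, and show that a damaged region can be repaired in time polynomially smaller than its size.

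The input is a directed planar graph with $n$ vertices. An \emph{update} sets the weight of one of its arcs to any value in $[0,\infty]$, so arcs can be deleted and restored. A \emph{query} asks for the distance between two vertices. Weights can be added, subtracted and compared in constant time. The notation $\Ot(\cdot)$ hides factors polylogarithmic in $n$, and ``with high probability'' means with probability $1-n^{-c}$ for any desired constant $c$.

\subsection{Related work}

\paragraph{Exact dynamic oracles.}
The $\Ot(n^{2/3})$ bound of~\cite{FR} was improved by logarithmic factors and extended to further kinds of updates in~\cite{Klein,INSW,KMNS,GK,CMT}. The recent overview of Karczmarz and W{\l}odarczyk~\cite{KW} lists $2/3$ as the best exponent for online exact distances. Das, Probst Gutenberg and Wulff-Nilsen~\cite{DGW} achieved $\Ot(\sqrt n)$ time when weights only decrease, and deduced the same bound for arbitrary weight updates that are given offline. The remaining difficulty is therefore a weight increase that comes without warning.

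\paragraph{Lower bounds.}
Abboud and Dahlgaard~\cite{AD} proved an $n^{1/2-o(1)}$ lower bound on the time per operation under the APSP conjecture. (A refutation of that conjecture has recently been announced; see the discussion in~\cite{KW}.) Bar-Natan et al.~\cite{BCGMW} adapted the construction to dynamic counting of shortest paths, under the OMv conjecture.

\paragraph{Reachability and approximate distances.}
Reachability can be maintained in $\Ot(\sqrt n)$ time when the embedding is fixed~\cite{DS}, and in $O(n^{0.664})$ time under arbitrary updates that preserve planarity~\cite{KW}. In undirected planar graphs, $(1+\epsilon)$-approximate distances can be maintained in $n^{o(1)}$ time~\cite{FGPP}.

\paragraph{Techniques that we build on.}
Storing paths of low congestion, so that a deletion destroys few of them, is a standard idea for dynamic shortest paths in general graphs~\cite{Thorup,ACK,PW,Mao}. Mao~\cite{Mao} estimates the congestion by sampling. Hitting paths by random vertices goes back to Ullman and Yannakakis~\cite{UY}, and sampling with repeatedly doubled weights to Clarkson~\cite{Clarkson}. Our recursion over the sources on a face follows the multiple-source shortest paths algorithm of~\cite{DKPW}.

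\subsection{Our results}

\begin{itemize}
\item In Section~\ref{sec:deletions} we maintain the boundary-to-boundary distances of an $r$-vertex region under $r^{1/3}$ online arc deletions, in $\Ot(r^{7/6})$ total time. This is the main technical result. It uses two tools that we develop in Section~\ref{sec:tools}.
\item In Section~\ref{sec:oracle} we obtain, for every $r\in[1,n]$, an exact dynamic oracle with $\Ot(r^{5/6})$ amortized update time and $\Ot(n/\sqrt r)$ worst-case query time. For $r=n^{3/4}$ both bounds are $\Ot(n^{5/8})$, after $\Ot(n^{9/8})$ preprocessing. For $r=n$ the query time is $\Ot(\sqrt n)$ and the update time is $\Ot(n^{5/6})$.
\end{itemize}

Randomness affects only the running time. The answers reveal nothing about our random choices, so the bounds also hold when each operation is chosen after seeing the previous answers.

We do not reach the $\Ot(\sqrt n)$ bound that is known offline. Our update bound is amortized, and we do not treat insertions of edges that are absent from the underlying planar graph.

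\section{Preliminaries}\label{sec:prelim}

We fix a plane embedding of the input graph $G$. We assume that every edge consists of two opposite arcs, by adding missing arcs with weight $\infty$. We also assume that every vertex has at most three incident edges, by replacing each vertex with a path of edges that have weight zero in both directions. We fix $r\in[1,n]$ and write $b=\sqrt r$. The sequence of operations has length polynomial in $n$.

\paragraph{Separators and recursive decompositions.}
The \emph{boundary} $\partial P$ of a subgraph $P$ consists of the vertices of $P$ that are incident to an edge outside $P$. We use the decomposition of Klein, Mozes and Sommer~\cite{KMS} in the following form.

\begin{lemma}\label{lem:dec}
In $\Ot(n)$ time we can partition the edges of $G$ into $O(n/r)$ \emph{regions}, each with $O(r)$ vertices and $O(b)$ boundary vertices, and build for every region a rooted forest of depth $O(\log n)$ as follows. Its nodes are connected subgraphs, called \emph{pieces}. The roots are the components of the region, the children of a piece partition its edges, and the leaves have constant size. The boundary of a piece lies on $O(1)$ of its faces, called \emph{holes}. If $N_P$ denotes the sum of $|\partial Q|$ over the children $Q$ of $P$, then
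\[
N_P=\Ot(b)\qquad\text{and}\qquad \sum_{P\text{ in the region}}N_P^2=\Ot(r).
\]
\end{lemma}

\begin{proof}
Apply~\cite{KMS} to a triangulation of $G$. It splits each subgraph $P$ in two by a cycle separator of size $O(\sqrt{|P|})$, balancing vertices, boundary vertices and holes in turn. All subgraphs have $O(1)$ holes, and the tree contains the required regions. Below a region it has depth $O(\log n)$ and total size $O(r)$ per level. Each step adds $O(b)$ boundary vertices, so all boundaries there have size $\Ot(b)$.

If $P$ has $\beta$ boundary vertices, the squared boundary sizes of its children sum to at most $1.1\beta^2+O(|P|)$. On every third level each child inherits at most $3\beta/4$ boundary vertices off the separator, and the sum is at most $0.7\beta^2+O(|P|)$. Since $0.7\cdot1.1^2<1$, the squared boundary sizes sum to $O(r)$ on every level.

Finally, discard the auxiliary edges, give each shared edge to one child only, and split every subgraph into its components. This preserves the bounds.
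\end{proof}

An edge lies in at most one piece of each depth, and a vertex in at most three. We assign each vertex of $\partial P$ to one of its occurrences on a hole. The vertices assigned to one hole, in cyclic order, form a \emph{side} of $P$. The \emph{terminals} of a non-leaf piece $P$ are the boundary vertices of its children. They include $\partial P$.

\paragraph{Lengths.}
We give every arc a vector length $(\delta,w,\rho,\kappa_1,\kappa_2,\dots)$ with $O(\log n)$ coordinates. Lengths are added coordinatewise and compared lexicographically.
\begin{itemize}
\item An arc of finite weight $w$ has $\delta=0$. An arc of weight $\infty$, called \emph{deleted}, has $\delta=1$ and $w=0$.
\item The coordinate $\rho$ is a fixed random integer between $1$ and a large polynomial in $n$.
\item For every piece and every pair of its holes, fix a simple path between the two holes in the dual of the piece. One coordinate $\kappa_i\in\{-1,0,1\}$ records the signed crossing of the arc with this path. Pieces of the same depth share these coordinates.
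\end{itemize}
All arcs have positive length, and deleting an arc gives it the largest length it can have. Deleted arcs remain in the graph, so the distance $d_P(u,v)$ inside a piece is always defined. The original distance is $\infty$ if the first coordinate of the vector distance is positive, and equals the second coordinate otherwise. By the isolation lemma~\cite{MVV}, with high probability all shortest paths, in all pieces and at all times, are unique. We use uniqueness only to bound the running time.

\paragraph{Sources on a side.}
We identify a side $X$ of $P$ with $\{1,\dots,m\}$. A cyclic interval of $X$ may be empty or all of $X$. The next lemma is the usual crossing argument.

\begin{lemma}\label{lem:four}
Let $u,v$ be vertices of $P$ and let $g(x)=d_P(x,u)-d_P(x,v)$ for $x\in X$. For every $\theta$, the sets $\{x:g(x)<\theta\}$ and $\{x:g(x)\le\theta\}$ are cyclic intervals.
\end{lemma}

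\begin{proof}
Otherwise there are $x_1,x_2,x_3,x_4$ in cyclic order with $\max(g(x_1),g(x_3))<\min(g(x_2),g(x_4))$. Shortest paths from $x_1,x_3$ to $u$ connect $x_1$ with $x_3$, and shortest paths from $x_2,x_4$ to $v$ connect $x_2$ with $x_4$. By planarity, the paths from $x_i$ and $x_j$ share a vertex for some odd $i$ and even $j$. Exchanging their suffixes gives $d_P(x_i,v)+d_P(x_j,u)\le d_P(x_i,u)+d_P(x_j,v)$. Hence $g(x_j)\le g(x_i)$, a contradiction.
\end{proof}

\paragraph{Dense distance graphs and FR-Dijkstra.}
The \emph{dense distance graph} $\DDG(P)$ has an arc of length $d_P(u,v)$ for all distinct $u,v\in\partial P$. A matrix $M$ is \emph{Monge} if $M_{ij}+M_{i'j'}\le M_{ij'}+M_{i'j}$ whenever $i<i'$ and $j<j'$. A \emph{block} consists of all arcs from an ordered set of tails to an ordered set of heads, where the matrix of their lengths is Monge. Decompositions of dense distance graphs into Monge matrices are well known~\cite{FR,MW}. We need one that can be found without reading the piece.

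\begin{lemma}\label{lem:blocks}
Given $\Ot(1)$-time access to the arc lengths of $\DDG(P)$, we can cover its arcs by blocks in $\Ot(|\partial P|)$ time. The tails of each block are consecutive on one side, and each vertex appears in $O(\log n)$ blocks.
\end{lemma}

\begin{proof}
For arcs within one side, halve the side recursively. The arcs from one half to the other form a block once the order of the heads is reversed.

Now consider two sides $u_1,\dots,u_p$ and $v_1,\dots,v_q$. Cut $P$ along the dual path between their holes and chain infinitely many copies. This gives a planar strip with vertices $(u_i)_{i\in\mathbb Z}$ on one border and $(v_j)_{j\in\mathbb Z}$ on the other. We number both sides from the cut, in the same direction. A $u_i$-to-$v_j$ walk in $P$ with crossing number $\kappa$ lifts to a $u_i$-to-$v_{j+\kappa q}$ walk. Let $D(i,j)$ be the $u_i$-to-$v_j$ distance in the strip. It exists because sums of finitely many positive lengths are well ordered. The matrix $D$ is Monge and $D(i+p,j+q)=D(i,j)$. Therefore
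\[
\Delta(i,j)=D(i,j+q)-D(i,j)=D(i-p,j)-D(i,j)
\]
is nonincreasing in $i$ and nondecreasing in $j$. Its crossing coordinate is nonzero, so $\Delta(i,j)\ne0$.

The minimum $d_P(u_i,v_j)=\min_\kappa D(i,j+\kappa q)$ is attained, so there is a least index $\alpha_i$ with $\Delta(i,\alpha_i)>0$. The minimizing lift of $v_j$ is the one in the window $[\alpha_i,\alpha_i+q)$. The crossing coordinate of $d_P(u_i,v_j)$ identifies this lift, so a binary search over $j$ finds $\alpha_i$. We have $\alpha_1\le\dots\le\alpha_p\le\alpha_1+q$. Thus the windows contain at most $2q$ indices $j$, and for each of them the indices $i$ whose windows contain $j$ form an interval. Split this interval into $O(\log n)$ dyadic intervals. Each dyadic interval, together with the indices $j$ that use it, is a submatrix of $D$ and hence a block.
\end{proof}

The following is FR-Dijkstra~\cite{FR}, with its subrow minimum queries answered by the structure of~\cite{KMNS}, which is built from entry access in near-linear time. We call it simply Dijkstra.

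\begin{theorem}[\cite{FR,KMNS}]\label{thm:FR}
Consider a graph with nonnegative lengths that is a union of blocks with $N$ tails and heads in total, and of $O(N)$ further arcs. Given $\Ot(1)$-time access to the lengths and arbitrary initial labels, we can compute the final labels of Dijkstra's algorithm and a shortest path forest in $\Ot(N)$ time.
\end{theorem}

Submatrices and transposes of Monge matrices are Monge, so we can also run Dijkstra on induced subgraphs and backwards.

Let $v$ be any vertex of a non-leaf piece $P$. Start with the children of $P$ and follow pieces containing $v$ down to a leaf, replacing each by its children. The resulting pieces partition the edges of $P$. The leaf and the dense distance graphs of the other pieces form the \emph{cone} of $v$. A path can pass from one of these pieces to another only at a boundary vertex. Hence Dijkstra on the cone finds the distances in $P$ from $v$ to all terminals, or from all terminals to $v$, in $\Ot(b)$ time.

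\section{Profiles and Hubs}\label{sec:tools}

\paragraph{Comparing profiles.}
Fix a piece $P$, its arc lengths, and a side $X=\{1,\dots,m\}$. A \emph{profile} is a function $x\mapsto d_P(x,v)+\theta$ on $X$, where $v$ is a vertex of $P$ and $\theta$ is a constant. By Lemma~\ref{lem:four}, one profile beats another on a cyclic interval. Binary search alone cannot find this interval, since the difference of the profiles may be constant except at a single source. Two range sums resolve this. Call a profile $f$ \emph{accessible} if $\sum_{x\in I}f(x)$ and $\sum_{x\in I}xf(x)$ can be computed in $\Ot(1)$ time for every interval $I$.

\begin{lemma}\label{lem:profiles}
\begin{enumerate}[label=(\alph*)]
\item For accessible profiles $f,f'$, the cyclic interval $\{x:f(x)\le f'(x)\}$ can be found in $\Ot(1)$ time.
\item The lower envelope of $q$ accessible profiles, each restricted to an interval, can be computed in $\Ot(q)$ time, as a list of intervals with a minimizing profile for each.
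\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $g=f-f'$. We first show how to test whether $g$ is constant on $I=[i,j]$. Put $h=g-g(i)$. The sets $\{h>0\}$ and $\{h<0\}$ are cyclic intervals that miss $i$, so they meet $I$ in intervals. Hence there is a half-integer $x_0$ such that all nonzero terms $(x-x_0)h(x)$, for $x\in I$, have the same sign. It follows that $h$ vanishes on $I$ if and only if $\sum_Ih(x)=\sum_Ixh(x)=0$.

By binary search with this test we can find, for any $x$, whether the first change of $g$ after $x$ is a rise, a fall, or does not exist. Suppose that the first change after $1$ is a rise; a fall is symmetric and a constant $g$ is trivial. By Lemma~\ref{lem:four}, $g$ is nondecreasing up to its maximum, then nonincreasing, and then nondecreasing with values at most $g(1)$. The last two parts may be empty. The sources before the first maximum are exactly those $x$ for which the next change is a rise and $g(x)\ge g(1)$. Among the remaining sources, those whose next change is a fall form a prefix. So two binary searches split $X$ into three intervals on which $g$ is monotone. One more search in each finds $\{g\le0\}$.

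(b) Break ties by a fixed order of the profiles. Two profiles change order at most twice on their common domain. The envelope is thus a Davenport--Schinzel sequence of order four, and has $\Ot(q)$ intervals~\cite{SA}. Compute it by divide and conquer. To merge two envelopes, apply (a) on each interval of their common refinement.
\end{proof}

\paragraph{Sampling hubs.}
A \emph{sampler} with parameters $\lambda,\tau\ge1$ maintains a growing set of vertices of a region, called its \emph{hubs}. It receives polynomially many \emph{reports}. Each report is a simple path that contains none of its current hubs. Reports may depend on the earlier behavior of the sampler, but they come from a family $\Pi$ of polynomially many paths that does not. For us, $\Pi$ is the family of shortest paths in all pieces at all times.

\begin{lemma}\label{lem:sampler}
There is a sampler for which, with high probability, the following holds for every $K$. After $K$ reports:
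\begin{enumerate}[label=(\alph*)]
\item every vertex lies on $O(\tau\log n)$ reported paths, counted with multiplicity;
\item there are $O((r/\lambda+K/\tau+\log n)\log n)$ hubs;
\item only $O(K/\tau+\log n)$ reports were \emph{selected}, and each has at most $\lambda$ vertices.
\end{enumerate}
The sampler takes $\Ot(r)$ time to start and $\Ot(\lambda)$ time per selected report. Any other report takes $\Ot(1)$ time, adds no hubs, and its path is never read.
\end{lemma}

\begin{proof}
Each vertex starts with one token. Whenever a token is created, including at the start, it makes its vertex a hub with probability $\min(1,c\log n/\lambda)$, for a large constant $c$. Each report is selected with probability $1/\tau$. A selected report doubles the number of tokens on each of its vertices. All coins are independent.

For a fixed path of $\Pi$, the probability that its first $\lceil\lambda\rceil$ tokens all fail is $n^{-\Omega(c)}$. So with high probability every reported path carries fewer than $\lambda$ tokens when it is reported. It then has fewer than $\lambda$ vertices, and selecting it creates fewer than $\lambda$ tokens. Chernoff bounds, applied to every prefix of the selection coins and of the token coins, give (c) and (b).

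A vertex lies on at most $1+\log_2\lambda$ selected paths, because each of them doubles its tokens. With high probability, more than this many of the first $O(\tau\log n)$ reports through a fixed vertex would be selected. This proves (a).
\end{proof}

\section{Dense Distance Graphs under Deletions}\label{sec:deletions}

In this section we fix one region and set
\[
T=\lceil r^{1/6}\rceil,\qquad k=T^2,\qquad\text{so that}\qquad Tkb=\Theta(r).
\]
The region undergoes at most $k$ arc deletions, which we group into \emph{phases} of $T$ deletions. We maintain $\Ot(1)$-time access to the dense distance graph of every piece, in $\Ot(rT)$ total time.

\paragraph{Warm-up.}
Suppose that a deletion changes many distances in a piece. Then many shortest paths shared a vertex $c$, and two runs of Dijkstra, from $c$ and to $c$, would have described all of them. We therefore keep $\Ot(k)$ hubs, recompute their distances after every deletion, and treat a distance individually only if its path has no hub. The sampler ensures that each deletion destroys few of these individual paths.

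Two problems remain. First, a deletion can expose new shortest paths that avoid all hubs, and we must find them without reading all distances. The sources served by one hub form an interval, so we can search recursively and skip whole intervals. Second, each step of this search needs the best last arc into a terminal, among $\Ot(b)$ arcs whose lengths are themselves changing. For arcs that did not change recently we search per source, using an old copy of the Monge blocks. For the other arcs we search per terminal, using Lemma~\ref{lem:profiles}. One step then costs $\Ot(T)$. A second sampler keeps the total number of steps at $\Ot(r)$.

\paragraph{The data structure.}
One \emph{main sampler}, with $\lambda=\tau=\lceil r/k\rceil$, runs throughout. In addition, every phase starts its own \emph{phase sampler}, with $\lambda=\lceil r/T\rceil$ and $\tau=\Lambda Tb$, where $\Lambda$ is a polylogarithmic factor fixed in Lemma~\ref{lem:counts}. Let $C$ be the set of hubs produced so far by all samplers, and let $C'\subseteq C$ be the hubs of the current phase sampler. The set $C$ only grows.

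For every non-leaf piece $P$ and every side $X$ of $P$ we keep a \emph{table}. It has an \emph{entry} $(x,z)$ with value $d_P(x,z)$ for every source $x\in X$ and every terminal $z$. The arcs of $\DDG(P)$ are among the entries of the tables of $P$, and we keep their blocks from Lemma~\ref{lem:blocks}.

A hub $c$ in $P$ \emph{covers} $(x,z)$ if $d_P(x,c)+d_P(c,z)=d_P(x,z)$. Some entries are marked as \emph{listed}. We maintain the invariant
\begin{equation}\label{inv}
\text{every entry is listed or is covered by a hub of $C$.}
\end{equation}
When an arc $e$ is deleted, the \emph{zone} of a table consists of the entries that had a shortest path through $e$ just before the deletion. We write $I_z$ for the set of sources $x$ such that $(x,z)$ is in the zone. An entry outside the zone keeps its value and its set of shortest paths.

Leaves are handled directly. All arcs of the dense distance graph of a leaf are listed. A deletion in the leaf puts all of them in the zone, and they are recomputed and listed again.

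The table of $(P,X)$ stores the following.
\begin{enumerate}[label=(\roman*)]
\item \emph{Values.} For each terminal $z$, the profile $d_P(\cdot,z)$ is stored as a partition of $X$ into \emph{records}. A record is either one source with its value, or an interval of sources with a constant and a pointer to an array $d_P(\cdot,c)$ computed when the record was written. Arrays are stored with prefix sums, and records are kept in a balanced tree with subtree sums. So the profile is accessible. Writing, splitting or removing a record takes $\Ot(1)$ time.

\item \emph{A snapshot.} This is an explicit copy of the dense distance graphs of the children of $P$, with their blocks, made at some earlier time. We also store the zones that the children have had since then. An arc of a child's dense distance graph is \emph{stable} if it was in none of these zones. It is \emph{fresh} if it was listed in the child after the snapshot and is still listed. A stable arc has the length recorded in the snapshot. Entries in a zone lose their marks, so every listed arc is stable or fresh.

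\item \emph{Tournaments.} For each $x\in X$ and each block $M$ of the snapshot, a \emph{tournament} holds the tails $u$ for which $(x,u)$ is listed. Given a head $z$ and an interval of tails, it returns the minimum of $d_P(x,u)+M_{uz}$ over the tails it holds in that interval.
\end{enumerate}
A tournament is a balanced binary tree over the tails, in the manner of~\cite{OvL}. By the Monge property, the heads for which the left subtree of a node is at least as good as its right subtree form a prefix. The node stores the end of this prefix. The minimum in a subtree is found by one descent, and an interval consists of $O(\log n)$ subtrees. To insert or remove a tail, we recompute the prefixes of its ancestors from the bottom up by binary search. Every operation takes $\Ot(1)$ time. Taking a snapshot and rebuilding all tournaments takes $\Ot(N_P^2)$ time.

\paragraph{Hub data.}
While we work on a table, the descendants of $P$ are already up to date. For every hub $c$ in $P$ we compute $d_P(\cdot,c)$ and $d_P(c,\cdot)$ on the terminals, using the cone of $c$. We also run Dijkstra on the children's dense distance graphs, with initial label $-d_P(x,c)$ at each $x\in X$. This gives, for every terminal $z$, the minimum of $d_P(x,z)-d_P(x,c)$ over $X$ and a source $x^*(c,z)$ that attains it. Finally, for every $z$ we compute the lower envelope of the profiles $d_P(\cdot,c)+d_P(c,z)$, once over $C$ and once over $C'$. All this takes $\Ot(b)$ time per hub in $P$.

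Given the value of an entry, the envelopes tell us in $\Ot(1)$ time whether it is covered. They also supply a covering hub, from $C'$ if possible. We can test a whole interval just as quickly.

\begin{lemma}\label{lem:interval}
Given the values of $(i,z)$ and $(j,z)$, we can decide in $\Ot(1)$ time whether a given hub $c$ covers $(x,z)$ for all $x\in[i,j]$.
\end{lemma}

\begin{proof}
We have $d_P(x,z)-d_P(x,c)\le d_P(c,z)$, with equality exactly for the covered sources. By Lemma~\ref{lem:four}, the covered sources form a cyclic interval, and so do the others. First check $i$ and $j$, and suppose that both are covered. If $x^*(c,z)$ is covered, then all sources are. Otherwise the uncovered sources form a cyclic interval that contains $x^*(c,z)$ and avoids $i$ and $j$. It meets $[i,j]$ if and only if $i<x^*(c,z)<j$.
\end{proof}

To \emph{list} an uncovered entry, we mark it, insert it into its tournaments, and report its shortest path to the main sampler. Whenever either sampler selects a report, we recompute the hub data of the current table before continuing.

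Only selected paths have to be written out. For this purpose, each value $d_P(x,z)$ with $z\neq x$ comes with the tail of the last arc on a shortest path in the union of the children's dense distance graphs. For a value obtained through a hub $c$, this is the last terminal before $z$ on the concatenated $x$-to-$c$ and $c$-to-$z$ paths in the cone. It is read from the two Dijkstra trees, and stored with the record or with the array. Following these pointers and expanding each arc recursively takes $\Ot(1)$ time per vertex of the path.

\paragraph{Initialization.}
We process the pieces from the bottom up. For each table we take a snapshot, compute all values by Dijkstra from every source, and compute the hub data. We then go over the entries one at a time, and list each entry that is uncovered when its turn comes.

\paragraph{The update.}
Let $e=(u,v)$ be the arc to be deleted, and let $\ell(e)$ be its length. Only the $O(\log n)$ pieces that contain $e$ are affected. Before changing anything we compute their zones. We have
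\[
I_z=\{x: d_P(x,u)+\ell(e)+d_P(v,z)\le d_P(x,z)\}.
\]
So $I_z$ is a cyclic interval. The cones of $u$ and $v$ and Lemma~\ref{lem:profiles}(a) give all these intervals in $\Ot(b)$ time per table.

We then delete $e$ and repair the affected pieces from the bottom up. Each table is repaired as follows, and afterwards the blocks of its piece are recomputed.
\begin{enumerate}
\item Unmark the listed entries of the zone and remove them from the tournaments. (For each terminal we keep its listed sources in a search tree.)
\item Take a new snapshot if, since the previous one, there were at least $T$ deletions in $P$ or more than $r/T$ listings in the children of $P$.
\item\label{step:fresh} For each terminal $z$ compute its \emph{fresh envelope}. Every fresh arc $(y,z)$ of a child $Q$ contributes the profile $d^{\mathrm{old}}_P(\cdot,y)+d_Q(y,z)$, restricted to $X\setminus I_y$. Here $d^{\mathrm{old}}_P$ denotes distances before the deletion, which item (i) still holds. These are accessible profiles of one graph, each restricted to at most two intervals, so Lemma~\ref{lem:profiles}(b) applies.
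\item Cut the zone out of the records, and compute the hub data.
\item Call $\textsc{Evaluate}(x,\{z:x\in I_z\})$ for $x\in\{1,m\}$. Then call $\textsc{Fill}(1,m,A)$, where $A$ is the set of all terminals.
\end{enumerate}

The procedure $\textsc{Evaluate}(x,S)$ computes the entries $(x,z)$ for $z\in S$. It gives each $z\in S$ the smallest of three initial labels:
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} the value at $x$ of the envelope of $z$ over the hubs $C$;
\item\label{E2} the value at $x$ of the fresh envelope of $z$;
\item\label{E3} the minimum of $d_P(x,y)+d_Q(y,z)$ over the stable arcs $(y,z)$ of the children $Q$ for which $(x,y)$ is listed.
\end{enumerate}
It runs Dijkstra on the subgraph of the children's dense distance graphs induced by $S$, and writes the final labels as records. It then goes over these entries one at a time and lists those that are uncovered.

A terminal $z$ is a head in $O(\log n)$ blocks of the snapshot. In each of them, the tails of its stable arcs form $O(T)$ intervals, because fewer than $T$ zones have been removed. So \ref{E3} takes $\Ot(T)$ tournament queries. Apart from selected reports, the procedure takes $\Ot(T|S|)$ time.

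The procedure $\textsc{Fill}(i,j,A)$ returns at once if $j\le i+1$ or $A$ is empty. Otherwise it applies to each $z\in A$ the first of the following rules that fits.
\begin{enumerate}[label=(F\arabic*)]
\item If $I_z$ has no source strictly between $i$ and $j$, drop $z$.
\item\label{F2} If $(i,z)$ is uncovered, keep $z$.
\item\label{F3} Choose a hub $c$ that covers $(i,z)$, from $C'$ if possible. If $c$ covers $(x,z)$ for all $x\in[i,j]$, write $O(1)$ records $d_P(\cdot,c)+d_P(c,z)$ for the sources of $I_z$ strictly between $i$ and $j$, and drop $z$.
\item\label{F4} Otherwise keep $z$. If $[i,j]\subseteq I_z$ and $c\notin C'$, report the shortest path of $(i,z)$ to the phase sampler.
\end{enumerate}
Let $A'$ be the set of kept terminals and let $x=\lfloor(i+j)/2\rfloor$. The procedure calls $\textsc{Evaluate}(x,\{z\in A':x\in I_z\})$, and then $\textsc{Fill}(i,x,A')$ and $\textsc{Fill}(x,j,A')$. The report in \ref{F4} is legal, since no hub of $C'$ covers $(i,z)$.

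\paragraph{Correctness.}
Assume that the children of $P$ have been repaired and satisfy~\eqref{inv}.

\begin{lemma}\label{lem:eval}
Suppose that the entries $(x,z)$ with $z\in S$ are in the zone, and that all other zone entries of $x$ are covered. Then $\textsc{Evaluate}(x,S)$ computes $d_P(x,z)$ for every $z\in S$.
\end{lemma}

\begin{proof}
Every finite label is the length of a walk in the current piece. For \ref{E2} this holds because old values are used only outside the zone. For \ref{E3} it holds because only stable arcs are used. If $(x,z)$ is covered, then \ref{E1} is already exact.

Suppose that $(x,z)$ is uncovered. Take a shortest path $x=y_0,y_1,\dots,y_p=z$ in the union of the children's dense distance graphs. No entry $(x,y_a)$ is covered, and no arc $(y_a,y_{a+1})$ is covered in its child, since either would give a shortest $x$-to-$z$ path through a hub. Let $y_a$ be the last vertex of the path outside $S$. It exists because $(x,x)$ is never in a zone.

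The entry $(x,y_a)$ is uncovered and $y_a\notin S$, so this entry is outside the zone. By~\eqref{inv} it is listed. By~\eqref{inv} for the child, the arc $(y_a,y_{a+1})$ is listed too, so it is fresh or stable. Hence \ref{E2} or \ref{E3} gives $y_{a+1}$ its exact distance. The rest of the path lies in $S$ and is found by Dijkstra.
\end{proof}

We claim that two conditions hold whenever $\textsc{Fill}(i,j,A)$ is called. First, all entries of the sources $i$ and $j$ are written correctly. Second, every zone entry $(x,z)$ with $i<x<j$ and $z\notin A$ is written correctly and is covered.

Both hold for the first call. By the first condition and Lemma~\ref{lem:interval}, the rules are applied correctly, so the second condition holds for $A'$ as well. Thus the hypothesis of Lemma~\ref{lem:eval} holds for the middle source. After it is evaluated, all its entries are correct, and both conditions hold for the recursive calls. In the end all values are correct. Each zone entry was either covered in \ref{F3}, or evaluated and then listed unless covered. So~\eqref{inv} is restored. This argument holds for every outcome of the random choices.

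\paragraph{Running time.}
We now assume that shortest paths are unique and that the conclusions of Lemma~\ref{lem:sampler} hold for all samplers. All counts are over the whole region.

\begin{lemma}\label{lem:counts}
For a suitable polylogarithmic $\Lambda$, there are $\Ot(r)$ listings, $\Ot(k)$ hubs and $\Ot(k)$ selected reports in total. Each phase sampler receives $\Ot(kb)$ reports, selects $\Ot(T)$ of them, and produces $\Ot(T)$ hubs.
\end{lemma}

\begin{proof}
There are $\Ot(r)$ entries by Lemma~\ref{lem:dec}, so $\Ot(r)$ listings are in force at the end. A listing in a table is cancelled only when its entry falls in a zone. Its shortest path is then still the one that was reported, and it contains the tail of the deleted arc. By Lemma~\ref{lem:sampler}(a), each of the $k$ deletions cancels $\Ot(r/k)$ listings. Leaves add $O(1)$ listings per deletion. So there are $\Ot(r)$ listings, and the main sampler has $\Ot(k)$ hubs and selected reports.

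Let $h$ be the final size of $C$, and fix a phase. A report to its sampler is associated with a table, an interval $[i,j]$ of the recursion, and a terminal $z$. Call it \emph{dead} if $(i,z)$ falls in a later zone of the phase, and \emph{live} otherwise. As above, there are $O(T\tau\log n)$ dead reports, where $\tau=\Lambda Tb$.

To count live reports, fix a table of $P$ and a terminal $z$. Let $h_P$ be the final number of hubs in $P$, and let $T_P$ be the number of deletions in $P$ during the phase. Say that a cyclic interval \emph{splits} $[i,j]$ if it contains some but not all of its sources. The intervals of the recursion form a fixed binary tree, and a cyclic interval splits at most two of them on each level.

Distinct live reports have distinct intervals, because a second report for $[i,j]$ requires $(i,z)$ to be in a later zone. Consider a live report. If a later $I_z$ of this phase meets $[i,j]$, then it splits $[i,j]$, since it misses $i$. Otherwise no entry $(x,z)$ with $x\in[i,j]$ has changed its shortest path. In that case, at the end of the phase, the sources covered by the hub chosen in \ref{F3} still split $[i,j]$. So there are $O((h_P+T_P)\log n)$ live reports for this table and terminal.

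A table has $\Ot(b)$ terminals, and each hub or arc lies in $O(\log n)$ pieces. The number of reports in the phase is therefore
\[
K\le\Lambda_0\,b\,(h+T)+O(T\tau\log n),
\]
where $\Lambda_0$ is polylogarithmic and does not depend on $\Lambda$. Choose $\Lambda$ to be a sufficiently large multiple of $\Lambda_0\log n$. By Lemma~\ref{lem:sampler}(b), the phase produces at most $\Ot(T)+h/(2T)$ hubs. There are at most $T$ phases, so $h\le\Ot(k)+h/2$, that is, $h=\Ot(k)$. Substituting this back gives $K=\Ot(kb)$, and $\Ot(T)$ hubs and selected reports per phase.
\end{proof}

\begin{lemma}\label{lem:kept}
Over all calls of \textsc{Fill}, a terminal is kept $\Ot(r)$ times.
\end{lemma}

\begin{proof}
There are $\Ot(k)$ table repairs, each with $\Ot(b)$ terminals. When $z$ is kept at $[i,j]$, one of four cases holds.
\begin{enumerate}
\item $[i,j]\not\subseteq I_z$. Then $I_z$ splits $[i,j]$. This happens $O(\log n)$ times per terminal and repair, so $\Ot(kb)$ times in total.
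\item $[i,j]\subseteq I_z$ and \ref{F2} applies. Then $(i,z)$ was listed during this repair. Each listing accounts for $O(\log n)$ intervals, so the total is $\Ot(r)$.
\item $[i,j]\subseteq I_z$ and \ref{F4} applies with $c\in C'$. The sources covered by $c$ split $[i,j]$. Since $|C'|=\Ot(T)$, this happens $\Ot(T)$ times per terminal and repair, so $\Ot(Tkb)$ times in total.
\item A report is sent to the phase sampler. This happens $\Ot(kb)$ times per phase, so $\Ot(Tkb)$ times in total.
\end{enumerate}
Since $Tkb=\Theta(r)$, the lemma follows.
\end{proof}

We can now add up the costs.
\begin{itemize}
\item \emph{Searching.} By Lemma~\ref{lem:kept}, the rules of \textsc{Fill} are applied $\Ot(r)$ times and $\Ot(r)$ entries are evaluated. This takes $\Ot(rT)$ time. Removing records and marks is charged to their creation.
\item \emph{Hub data.} It is computed once per repair and once per selected report, so $\Ot(k)$ times. Each computation takes $\Ot(kb)$ time, and $k^2b=\Theta(rT)$. This also pays for zones and blocks.
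\item \emph{Snapshots.} A deletion counts towards $O(\log n)$ tables and a listing towards $O(1)$. Hence $\Ot(k/T+r/(r/T))=\Ot(T)$ snapshots are taken after initialization, each in $\Ot(r)$ time.
\item \emph{Fresh envelopes.} In Step~\ref{step:fresh} there are at most $r/T$ fresh arcs. Over all repairs the step takes $\Ot(k(b+r/T))=\Ot(rT)$ time.
\item \emph{Samplers.} Each of the at most $T+1$ samplers takes $\Ot(r)$ time, including the time to write out its selected paths.
\item \emph{Initialization.} Apart from selected reports, it takes $\Ot(r+\sum_P(N_P^2+h_Pb))=\Ot(r+kb)$ time.
\end{itemize}
This proves the following theorem.

\begin{theorem}\label{thm:deletions}
Under at most $k=\lceil r^{1/6}\rceil^2$ online arc deletions in a region, we can maintain $\Ot(1)$-time access to the dense distance graph of each of its pieces, together with its blocks. The values are always correct. With high probability, the total time including initialization is $\Ot(r^{7/6})$.
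\end{theorem}

\section{The Dynamic Oracle}\label{sec:oracle}

\paragraph{The data structure.}
Each region groups its own updates into \emph{epochs} of $k$ updates. Let $H$ be the region as it was at the start of the epoch, except that every arc updated during the epoch is deleted. So $H$ undergoes only deletions, and we maintain it by Theorem~\ref{thm:deletions}. When the epoch ends, we start again from the current weights.

Write $d^H_P$ for distances in a piece under the lengths of $H$, and $d_P$ for distances under the current lengths. Let $U_P$ be the set of tails of the arcs of $P$ that were updated during the epoch. Then
\begin{equation}\label{eq:true}
d_P(x,z)=\min\Bigl\{d^H_P(x,z),\ \min_{c\in U_P}\bigl(d_P(x,c)+d_P(c,z)\bigr)\Bigr\}.
\end{equation}
Indeed, lengths in $H$ are at least the current lengths, so no term is smaller than $d_P(x,z)$. A current shortest path either uses an updated arc, and then visits $U_P$, or has the same length in $H$.

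For every non-leaf piece $P$, side $X$ and vertex $z\in\partial P$, we store the lower envelope of the profiles $d_P(\cdot,c)+d_P(c,z)$ for $c\in U_P$. By~\eqref{eq:true}, this gives $\Ot(1)$-time access to the current $\DDG(P)$. We also store its blocks.

\paragraph{The update.}
We delete the updated arc in $H$, unless it is already deleted. We then process the $O(\log n)$ pieces that contain it from the bottom up, handling the leaf directly. For a piece $P$ and each $c\in U_P$, we run Dijkstra in both directions on the cone of $c$, using the current dense distance graphs of the descendants of $P$. We rebuild the envelopes by Lemma~\ref{lem:profiles} and the blocks by Lemma~\ref{lem:blocks}. This takes $\Ot(kb)=\Ot(r^{5/6})$ time.

An epoch thus takes $\Ot(r^{7/6})$ time. A completed epoch is charged to its $k=\Theta(r^{1/3})$ updates, which gives $\Ot(r^{5/6})$ per update. Each of the $O(n/r)$ regions has at most one incomplete epoch. We charge these to the preprocessing, for a total of $\Ot(nr^{1/6})$.

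\paragraph{The query.}
Given $u$ and $v$, we start with the root pieces of all regions. As in the definition of a cone, we replace pieces by their children down to a leaf containing $u$ and a leaf containing $v$. (Isolated vertices are trivial.) The resulting pieces partition the edges of $G$, and their total boundary size is $\Ot(n/\sqrt r+\sqrt r)=\Ot(n/\sqrt r)$. We run Dijkstra from $u$ on the union of the two leaves and the current dense distance graphs of the other pieces. By Theorem~\ref{thm:FR}, this gives the $u$-to-$v$ distance in $\Ot(n/\sqrt r)$ time.

This completes the proof of our main theorem.

\begin{theorem}\label{thm:main}
Let $G$ be a directed planar graph with $n$ vertices and arc weights in $[0,\infty]$, and let $r\in[1,n]$. There is an online data structure that supports arbitrary arc weight updates and answers every distance query exactly, in $\Ot(n/\sqrt r)$ worst-case time. With high probability, the preprocessing and any polynomial number $U$ of updates take $\Ot(nr^{1/6}+Ur^{5/6})$ time in total.

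In particular, for $r=n^{3/4}$, the preprocessing time is $\Ot(n^{9/8})$, the amortized update time is $\Ot(n^{5/8})$, and the query time is $\Ot(n^{5/8})$.
\end{theorem}

\begin{thebibliography}{99}\small
\bibitem{AD} A. Abboud and S. Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms. FOCS 2016.
\bibitem{ACK} I. Abraham, S. Chechik and S. Krinninger. Fully dynamic all-pairs shortest paths with worst-case update-time revisited. SODA 2017.
\bibitem{BCGMW} A. Bar-Natan, P. Charalampopoulos, P. Gawrychowski, S. Mozes and O. Weimann. Fault-tolerant distance labeling for planar graphs. arXiv:2102.07154, 2021.
\bibitem{CMT} P. Charalampopoulos, S. Mozes and B. Tebeka. Exact distance oracles for planar graphs with failing vertices. SODA 2019.
\bibitem{Clarkson} K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. J. ACM, 1995.
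\bibitem{DKPW} D. Das, E. Kipouridis, M. Probst Gutenberg and C. Wulff-Nilsen. A simple algorithm for multiple-source shortest paths in planar digraphs. SOSA 2022.
\bibitem{DGW} D. Das, M. Probst Gutenberg and C. Wulff-Nilsen. A near-optimal offline algorithm for dynamic all-pairs shortest paths in planar digraphs. SODA 2022; arXiv:2606.01809.
\bibitem{DS} K. Diks and P. Sankowski. Dynamic plane transitive closure. ESA 2007.
\bibitem{FR} J. Fakcharoenphol and S. Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. FOCS 2001; J. Comput. Syst. Sci., 2006.
\bibitem{FGPP} A. Filtser, G. Goranci, N. Patel and M. Probst Gutenberg. Near-optimal $(1+\epsilon)$-approximate fully-dynamic all-pairs shortest paths in planar graphs. FOCS 2024.
\bibitem{GK} P. Gawrychowski and A. Karczmarz. Improved bounds for shortest paths in dense distance graphs. ICALP 2018.
\bibitem{INSW} G. F. Italiano, Y. Nussbaum, P. Sankowski and C. Wulff-Nilsen. Improved algorithms for min cut and max flow in undirected planar graphs. STOC 2011.
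\bibitem{KMNS} H. Kaplan, S. Mozes, Y. Nussbaum and M. Sharir. Submatrix maximum queries in Monge matrices and partial Monge matrices, and their applications. ACM Trans. Algorithms, 2017.
\bibitem{KW} A. Karczmarz and M. W{\l}odarczyk. Breaking two barriers for dynamic planar reachability. arXiv:2610.13473, 2026.
\bibitem{Klein} P. N. Klein. Multiple-source shortest paths in planar graphs. SODA 2005.
\bibitem{KMS} P. N. Klein, S. Mozes and C. Sommer. Structured recursive separator decompositions for planar graphs in linear time. STOC 2013.
\bibitem{Mao} X. Mao. Fully dynamic all-pairs shortest paths: likely optimal worst-case update time. STOC 2024.
\bibitem{MW} S. Mozes and C. Wulff-Nilsen. Shortest paths in planar graphs with real lengths in $O(n\log^2n/\log\log n)$ time. ESA 2010.
\bibitem{MVV} K. Mulmuley, U. V. Vazirani and V. V. Vazirani. Matching is as easy as matrix inversion. Combinatorica, 1987.
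\bibitem{OvL} M. H. Overmars and J. van Leeuwen. Maintenance of configurations in the plane. J. Comput. Syst. Sci., 1981.
\bibitem{PW} M. Probst Gutenberg and C. Wulff-Nilsen. Fully-dynamic all-pairs shortest paths: improved worst-case time and space bounds. SODA 2020.
\bibitem{SA} M. Sharir and P. K. Agarwal. \emph{Davenport--Schinzel Sequences and Their Geometric Applications}. Cambridge University Press, 1995.
\bibitem{Thorup} M. Thorup. Worst-case update times for fully-dynamic all-pairs shortest paths. STOC 2005.
\bibitem{UY} J. D. Ullman and M. Yannakakis. High-probability parallel transitive-closure algorithms. SIAM J. Comput., 1991.
\end{thebibliography}

\end{document}
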